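# The Grothendieck–Serre conjecture for classical groups over all regular local rings, and the Claborn–Fossum conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grothendieck–Serre conjecture over every regular local ring, ramified or not, for all reductive groups of classical type or type $G_2$, and for all quasi-split groups without factors of type $E_8$. In dimension two we prove it for all reductive groups. We also prove the Claborn–Fossum conjecture on Chow groups of regular local rings, and Colliot-Thélène's isotropy conjecture in every residue characteristic. The main new ingredient is a weak resolution theorem: every quasi-projective variety or arithmetic variety has a projective birational model with only complete intersection singularities.

## 1. Introduction

Let $R$ be a regular local ring with fraction field $K$, and let $G$ be a reductive $R$-group scheme. The Grothendieck–Serre conjecture asserts that a $G$-torsor over $R$ is trivial if it is *generically trivial*, that is, trivial over $K$.

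### Previous results

Fedorov and Panin [FP] proved the conjecture when $R$ contains an infinite field, and Panin [Pa] when $R$ contains any field. After work of Česnavičius, Fedorov, Guo and others, Liu [L] proved it when $R$ is unramified.

The *ramified* case remains: $R$ has characteristic zero and its residue characteristic $p>0$ lies in $\mathfrak m^2$. The following cases were known, besides some sporadic ones listed in [L]:

- tori [CTS];
- discrete valuation rings and Henselian rings [Ni, Gu1];
- quasi-split groups when $\dim R=2$ [Gu2];
- the groups $\mathrm{SO}(q)$ when $2\in R^\times$ [T].

Ramified rings do behave differently. Gersten injectivity in higher $K$-theory fails for them [Fe, O].

### Results

Write the simply connected cover of the derived group of $G$ as
$$G^{sc}=\prod_i \operatorname{Res}_{R_i/R}G_i,$$
where the $R_i$ are connected finite étale $R$-algebras and the $G_i$ are absolutely almost simple. Consider the condition

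> $(*)$ each $G_i$ is of type $A_n$, $B_n$, $C_n$, non-trialitarian $D_n$ or $G_2$, or is quasi-split and not of type $E_8$.

**Theorem A.** *Let $R$ be any regular local ring, $G$ a reductive $R$-group scheme, and $E$ a generically trivial $G$-torsor.*

1. *If $G$ satisfies $(*)$, then $E$ is trivial.*
2. *If $\dim R\le2$, then $E$ is trivial.*
3. *In all cases, $E$ is trivialized by finitely many finite étale $R$-algebras whose degrees have greatest common divisor $1$.*

By twisting, $H^1(R,G)\to H^1(K,G)$ is injective whenever all the $G_i$ are classical or of type $G_2$. For example, if $D$ is an Azumaya $R$-algebra, a unit of $R$ that is a reduced norm from $D_K$ is a reduced norm from $D$.

Theorem A does not settle the whole conjecture. It leaves open the case where $R$ is ramified of dimension at least three and $(*)$ fails. Our proof reduces that case to a question about fields, due to Serre: does a torsor with a zero-cycle of degree one have a rational point? A positive answer for simply connected semisimple groups in characteristic zero would give the full conjecture.

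**Theorem B** (Claborn–Fossum conjecture [CF]). *For every regular local ring $R$ and every $h>0$, the Chow group $\mathrm{CH}^h(\operatorname{Spec}R)$ is zero.*

This is the degree-zero case of Gersten's conjecture. It was known in equal characteristic, following Quillen [Q], for rings smooth over a discrete valuation ring [GL], and up to torsion [GS]. The preprint [X] derives such vanishing from a resolution hypothesis.

**Theorem C.** *A nonsingular quadratic form over any regular local ring $R$ that is isotropic over $K$ has a unimodular isotropic vector over $R$.*

Tursunbaev [T] proved this when $2\in R^\times$. The new case is that of mixed characteristic $(0,2)$.

Call a locally Noetherian scheme *lci* if its local rings are complete intersections.

**Theorem D.** *Let $X$ be an integral quasi-projective scheme over a field or a Dedekind domain. There is a projective birational morphism $Y\to X$ with $Y$ integral and lci.*

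The established substitutes for resolution in all dimensions and characteristics are Cohen–Macaulay modifications (Kawasaki, Česnavičius) and regular alterations (de Jong, Gabber). The degree of such an alteration may be divisible by $p$. Proofs of resolution in positive characteristic have been announced, for instance in [H]. We do not use them.

### Method

Panin–Pimenov and Tursunbaev [T, Lemma 2.1] showed how to lower the dimension of the closed fiber of a projective lci $R$-scheme. Applied to Gabber's alterations, this gives information away from $p$. Theorem D supplies an lci scheme of degree one, and so gives integral information.

This produces the étale covers of Theorem A(3). Unlike a generic trivialization, those covers lift to an unramified regular ring surjecting onto $R$. There we apply the known cases of Serre's question, and then Liu's theorem.

### Results used

We use intersection theory over a regular base as in [Fu, §20.1], and the following results. The sources [L] and [Na] are preprints.

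**(E1)** [Po] Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$. After localizing, all maps may be taken local.

**(E2)** The Grothendieck–Serre conjecture holds for tori, for discrete valuation rings, and for rings containing a field. It also holds for Noetherian semilocal rings that are flat and geometrically regular over a Dedekind ring [L].

**(E3)** [Na] An isotrivial reductive group scheme $G$ is a fiberwise dense open subscheme of a smooth projective scheme $\overline G$ to which the translation actions extend.

**(E4)** [B] Over a field of characteristic zero, a torsor under a simply connected semisimple group satisfying $(*)$ has a rational point if it has a zero-cycle of degree one.

**(E5)** (Gille, Merkurjev; see [M].) Let $\mu:G\to T$ be a homomorphism from a reductive group onto a torus, over a field $F$ of characteristic zero. If $L/F$ is finite and $g\in G(L)$ is $R$-trivial in Manin's sense, then $N_{L/F}(\mu(g))\in\mu(G(F))$. This applies to $g=\lambda(f)$ for a cocharacter $\lambda$ of $G_L$ and $f\in L^\times$.

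**(E6)** [GN] A nonsingular quadratic form over any semilocal ring is isotropic if it becomes so over a finite étale algebra of constant odd degree.

**(E7)** [GS] Let $X$ be a finite-dimensional regular Noetherian scheme and $W\subset X$ a closed subset. The classes in $K_0^W(X)_{\mathbb Q}$ supported in codimension $\ge j$ form the sum of the Adams eigenspaces of weights $\ge j$. Hence pullback between such schemes preserves this filtration.

**(E8)** [Č, §6.1] Along a Henselian pair one can lift finite étale algebras, semisimple groups, torsors under them, and sections of smooth quasi-projective schemes.

We also use three standard facts. An lci scheme is Cohen–Macaulay. Its effective Cartier divisors are lci. Any closed immersion of it into a regular scheme is a regular immersion.

## 2. Complete intersection models

Let $O$ be a field or a Dedekind domain. For a dominant morphism $Y\to B$ of integral $O$-schemes of finite type, with $y\mapsto b$, the dimension formula reads
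$$\dim\mathcal O_{Y,y}+\operatorname{trdeg}_{k(b)}k(y)=\dim\mathcal O_{B,b}+\operatorname{trdeg}_{k(B)}k(Y).\tag{1}$$

Let $F$ be a finitely generated extension of $\operatorname{Frac}O$. A *good model* of $F$ is an integral projective lci $O$-scheme $Y$ with function field $F$, together with a *boundary*. The boundary is a finite family $(D_i)$ of effective Cartier divisors such that, for each index set $I$, every component of $D_I=\bigcap_{i\in I}D_i$ has codimension $|I|$. The $D_i$ may be singular, reducible or nonreduced.

A Cartier divisor is *monomial* if it is an integral combination of the $D_i$. An element of $F^\times$ is monomial if its divisor is.

### Boundary blow-ups

**Lemma 2.1.** *The blow-up $Y'$ of a good model along $D_i\cap D_j$, for $i\ne j$, is a good model. Its boundary consists of the exceptional divisor $D$, the divisors $D_i-D$ and $D_j-D$, and the pullbacks of the other $D_l$.*

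*Proof.* Local equations $a,b$ of $D_i,D_j$ form a regular sequence. Thus $Y'$ has the hypersurface charts $a=bu$ and $b=av$, so it is lci. It is integral because $Y$ is.

On the first chart, $D=V(b)$, $D_i-D=V(u)$, and $D_j-D$ is empty. Let $\mathbf c$ be equations of some of the other boundary divisors. Then
$$V(b,u,\mathbf c)\cong V_Y(a,b,\mathbf c),\qquad V(b,\mathbf c)\cong V_Y(a,b,\mathbf c)\times\mathbb A^1,\qquad V(u,\mathbf c)\cong V_Y(a,\mathbf c).$$
These have the required codimensions by (1). So does $V(\mathbf c)$, because $Y'\to Y$ is an open immersion off $D$. ∎

We call this a *boundary blow-up*. Monomial divisors pull back to monomial divisors. The next lemma is the standard toric principalization argument, as in De Concini–Procesi and Goward.

**Lemma 2.2.** *After finitely many boundary blow-ups, any given finite set of monomial divisors is totally ordered near every point.*

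*Proof.* It suffices to treat two divisors. Write their difference as $\sum c_iD_i$. Call $(i,j)$ *bad*, of weight $c_i-c_j$, if $c_i>0>c_j$ and $D_i\cap D_j\neq\varnothing$.

Blow up a bad pair $(i,j)$ of maximal weight. This pair disappears, and the exceptional divisor has coefficient $c_i+c_j$. A new bad pair consists of the exceptional divisor and some $D_l$ meeting $D_i\cap D_j$. If $c_i+c_j>0>c_l$, its weight is smaller than that of the old bad pair $(i,l)$. The other case is symmetric.

So the number of bad pairs of maximal weight drops. Eventually there are no bad pairs. ∎

Distinct boundary divisors share no component, so the local ordering is coefficientwise. Hence the minimum and maximum of a locally totally ordered finite set of monomial divisors are monomial. Each agrees locally with a member of the set.

### Making functions monomial

**Proposition 2.3.** *For every finite set $\Sigma\subset F^\times$ there is a good model of $F$ on which all elements of $\Sigma$ are monomial.*

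The proof uses expansions in polynomials of increasing degree, in the spirit of MacLane's key polynomials. Popescu has studied a local analogue, in which valuation rings are written as limits of complete intersections.

*Proof.* For $F=\operatorname{Frac}O$, take $\operatorname{Spec}O$ with the zeros and poles of $\Sigma$ as boundary. By induction on the number of generators, assume the proposition for $F_0$, and let $F$ be a simple extension of $F_0$.

**Step 1: a list of polynomials.** Suppose first that $F=F_0(x)$ with $x$ transcendental. Choose distinct monic irreducible polynomials
$$\varphi_1=x,\ \varphi_2,\dots,\varphi_N\in F_0[x]$$
of nondecreasing degree. We require that they include all irreducible factors of the numerators and denominators of $\Sigma$. We also require the following closure property. For $j<m$, write
$$\varphi_m=\sum_i a_{ijm}\varphi_j^{\,i},\qquad \deg a_{ijm}<\deg\varphi_j.\tag{2}$$
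Then each nonzero $a_{ijm}$ must be a constant times a product of polynomials $\varphi_l$ with $l<j$.

Such a finite list exists. Process the degrees $d$ from the largest downward. At degree $d$, expand each listed polynomial of degree $\ge d$ with respect to each listed polynomial of degree $d$, and add the irreducible factors of the coefficients. Only polynomials of degree $<d$ are added, so the process terminates.

Choose a good model $B$ of $F_0$ on which the constant factors of the elements of $\Sigma$ and of the nonzero $a_{ijm}$ are monomial. Let $\Lambda_n\subset F^\times$ be the group generated by $F_0^\times$ and $\varphi_1,\dots,\varphi_n$. We construct good models $Y_n$ of $F$, lying over $B$, such that:

- (a) the chosen constants and $\varphi_1,\dots,\varphi_n$ are monomial;
- (b) each boundary divisor locally has an equation in $\Lambda_n$;
- (c) for $y\mapsto b$, the ring $\mathcal O_{Y_n,y}$ is a localization of an $\mathcal O_{B,b}$-algebra generated by elements of $\Lambda_n$.

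Take $Y_1=\mathbb P^1_B$. Its boundary consists of the pulled-back boundary of $B$ and the sections $0$ and $\infty$. Boundary blow-ups preserve (a), (b) and (c).

**Step 2: the next divisor.** Suppose $Y_n$ is constructed, and put $m=n+1$. For $j\le n$, all nonzero terms on the right of (2) are monomial. By Lemma 2.2, we may pass to a model $Y$ on which their divisors are locally totally ordered. Put
$$A_j=\min_i\operatorname{div}(a_{ijm}\varphi_j^{\,i}),\qquad A=\max_{j\le n}A_j,\qquad H=\operatorname{div}(\varphi_m)-A.$$
Locally $A$ equals some $A_j$. So (2) shows that $H$ is an effective Cartier divisor.

We claim that $H$ contains no component of any $D_I$. Granting this, add $H$ to the boundary of $Y$. The result is a good model $Y_{n+1}$ satisfying (a), (b) and (c).

**Step 3: proof of the claim.** Let $\eta$ be the generic point of a component of $D_I$, with $r=|I|\geq1$. Let $b$ be its image in $B$, and put $e=\dim\mathcal O_{B,b}$.

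Choose local equations $y_1,\dots,y_r\in\Lambda_n$ of the $D_i$ with $i\in I$. They form a regular sequence and a system of parameters of $\mathcal O_{Y,\eta}$. Hence
$$\mathcal O_{Y,\eta}[y_2/y_1,\dots,y_r/y_1]\big/\mathfrak m_\eta$$
is a polynomial ring in $r-1$ variables over $k(\eta)$. So there is a valuation $w$ of $F$, centered at $\eta$, for which the residues of $y_2/y_1,\dots,y_r/y_1$ are algebraically independent over $k(\eta)$.

By (c) and (1), the residues of the elements of $\Lambda_n$ of value zero generate a field whose transcendence degree over $k(b)$ is at least
$$\operatorname{trdeg}_{k(b)}k(\eta)+r-1=e.\tag{3}$$

Extend $w$ to $\overline{F_0}(x)$. Call a nonzero element $z$ *almost constant* if $w(z-c)>w(z)$ for some $c\in\overline{F_0}$. These elements form a multiplicative group containing $F_0^\times$.

Suppose that every element of $\Lambda_n$ is almost constant. If $e=0$, then $w$ is trivial on $\overline{F_0}$. This gives $w(y_1)=0$, which is false. If $e>0$, the residues in (3) lie in the residue field of $w|_{\overline{F_0}}$. But $w|_{F_0}$ is nontrivial and dominates $\mathcal O_{B,b}$. By Abhyankar's inequality, that residue field has transcendence degree at most $e-1$ over $k(b)$. This contradicts (3).

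Thus there is a least $j\le n$ such that $\varphi_j$ is not almost constant. For every $\alpha\in\overline{F_0}$ we then have
$$w(\varphi_j-\alpha)=\min\{w(\varphi_j),w(\alpha)\}.$$
By factoring into linear factors, we see that $w$ is a Gauss valuation on $\overline{F_0}[\varphi_j]$:
$$w\Big(\sum_i c_i\varphi_j^{\,i}\Big)=\min_i w(c_i\varphi_j^{\,i})\qquad(c_i\in\overline{F_0}).$$
The same formula holds for almost constant coefficients, since replacing them by constants changes each term by one of larger value.

By the minimality of $j$ and Step 1, the nonzero $a_{ijm}$ are almost constant. Evaluating $w$ on local equations at $\eta$, we get
$$w(\varphi_m)=w(A_j)\le w(A).$$
Hence $\eta\notin H$, which proves the claim. The model $Y_N$ settles the transcendental case.

**Step 4: algebraic extensions.** Now let $F=F_0[x]/(\varphi)$, with $\varphi$ monic irreducible of degree $>1$. Represent the elements of $\Sigma$ by polynomials prime to $\varphi$. Apply Steps 1–3 to these polynomials together with $\varphi$.

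The generic fiber of $Y_N\to B$ is $\mathbb P^1_{F_0}$, because all centers have codimension two. Exactly one boundary divisor $D$ contains the point $\{\varphi=0\}$ of this fiber. Its coefficient in $\operatorname{div}\varphi$ is $1$.

Let $U\subset Y_N$ be the complement of the other boundary divisors, and let $B^\circ$ be the complement of the boundary of $B$. The exceptional divisors, the preimage of $B\setminus B^\circ$, and the preimage of the section $\infty$ are unions of boundary divisors other than $D$. So $U$ is an open subscheme of $\mathbb A^1_{B^\circ}$, and $D\cap U=V(\varphi)\cap U$.

The nonzero coefficients of $\varphi$ are monomial on $B$, by (2) with $j=1$. Hence $V(\varphi)$ is finite flat over $B^\circ$. Its generic fiber is integral, so it is integral. Since $D\cap U$ is dense in the Cohen–Macaulay scheme $D$, the scheme $D$ is integral.

Thus $D$, with the restrictions of the other boundary divisors, is a good model of $F$. The divisors of our representatives do not involve $D$. They restrict to $D$ and show that $\Sigma$ is monomial. ∎

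**Proof of Theorem D.** We may assume that $X$ is closed in $\mathbb P^n_O$. Replacing $O$ by a residue field if necessary, we may assume that $X$ dominates $\operatorname{Spec}O$.

Write the generic point of $X$ as $[f_0:\dots:f_n]$. By Proposition 2.3 and Lemma 2.2, there is a good model $Y$ of $k(X)$ on which the divisors of the nonzero $f_i$ are locally totally ordered. Then $[f_0:\dots:f_n]$ defines a morphism $Y\to X$. It is projective and birational. ∎

By spreading out and localizing, Theorem D also applies to integral projective schemes over a ring essentially of finite type over $\mathbb Z$.

## 3. A moving lemma

Let $(R,\mathfrak m,k)$ be a regular local ring, and put $S=\operatorname{Spec}R$. For an integral $S$-scheme $V$ of finite type whose generic point maps to $v\in S$, put
$$\delta(V)=\operatorname{trdeg}_{k(v)}k(V)-\dim\mathcal O_{S,v}.$$
We grade Chow groups $\mathrm{CH}_r$ by $\delta$. Thus multisections have $\delta=0$, and $\mathrm{CH}^h(S)=\mathrm{CH}_{-h}(S)$. For a proper map $Y\to P$, write $[Y\to P]$ for the pushforward of the fundamental cycle.

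Fix a smooth projective $S$-scheme $P$. Working componentwise, assume that it has pure relative dimension. Fix also an open $U\subset P$ that is dense in the closed fiber.

The following construction is that of Panin–Pimenov and [T, Lemma 2.1]. We need it as an identity of cycles, and also for $r<0$.

**Lemma 3.1.** *Assume that $k$ is infinite. Let $Y\to P$ be projective, with $Y$ lci of pure $\delta$-dimension $r$. Embed $Y$ in $Q=P\times\mathbb P^n$ with codimension $c\geq1$. Then there exist*

- *a complete intersection $C\subset Q$ of $c$ sections of a very ample line bundle, and*
- *a projective map $Y'\to C$, with $Y'$ lci of pure $\delta$-dimension $r$ or empty,*

*such that:*

1. *$[Y\to P]+[Y'\to P]=[C\to P]$ as cycles;*
2. *$\dim Y'_k\le\max(r,\dim Y_k-1)$, where a negative bound means that $Y'$ is empty;*
3. *if $r=\dim Y_k=0$, then $Y'$ is finite étale over $S$ and maps into $U$.*

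*Given a Noetherian $S$-scheme $S'$, we may also arrange that $(C\setminus Y)_{S'}$ has codimension at least $c$ in $(Q\setminus Y)_{S'}$.*

*Proof.* Since $Q$ is regular, $Y\subset Q$ is a regular immersion. Let $\mathcal I$ be its ideal and $\pi:Q'\to Q$ its blow-up. Locally $Q'$ is cut out by $c-1$ equations in $Q\times\mathbb A^{c-1}$. So it is lci, of pure $\delta$-dimension $r+c$. The exceptional divisor $D$ is a $\mathbb P^{c-1}$-bundle over $Y$. Hence
$$\dim Q'_k\le\max(r+c,\ \dim Y_k+c-1).\tag{4}$$

Choose $m\geq1$ such that $\mathcal I(m-1)$ is globally generated, and put $V=H^0(Q,\mathcal I(m))$. Then $V$ generates the line bundle $\pi^*\mathcal O(m)(-D)$, and it defines an immersion of $Q\setminus Y$.

Choose $s_1,\dots,s_c\in V$ successively, viewing them as sections of this line bundle. We require that $s_i$ vanish identically on no component of the zero scheme of $s_1,\dots,s_{i-1}$ in any of
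$$Q',\qquad D,\qquad Q'_k,\qquad D_k,\qquad (Q\setminus Y)_{S'}.$$
This asks for nonvanishing at finitely many points of $Q'$. Specializing these points to $Q'_k$, we need only avoid finitely many proper subspaces of $V\otimes k$. That is possible because $k$ is infinite.

Let $Y'\subset Q'$ and $C\subset Q$ be the zero schemes of the $s_i$. Then $Y'$ is lci of pure $\delta$-dimension $r$, and assertion 2 follows from (4).

The components of $Y'\cap D$ have $\delta=r-1$. So no component of $Y'$ lies in $D$, and $Y'$ is empty over the generic points of $Y$. By Nakayama's lemma, the $s_i$ generate $\mathcal I(m)$ at those points. Thus $C=Y$ near the generic points of $Y$, while $C\setminus Y=Y'\setminus D$. It follows that $C$ has pure codimension $c$, and that assertion 1 holds.

In case 3 we have $\dim D_k=c-1$, so $Y'$ misses $D$. By Bertini's theorem on $Q_k\setminus Y_k$, we can also choose the $s_i$ so that $Y'_k$ is étale and lies over $U$. The Jacobian criterion shows that $Y'\to S$ is étale along its closed fiber. Being proper, it is finite étale and lies over $U$. ∎

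**Theorem 3.2.** *Suppose that $R$ is essentially of finite type over $\mathbb Z$. Then $\mathrm{CH}_r(P)=0$ for $r<0$. The group $\mathrm{CH}_0(P)$ is generated by classes $[T\to P]$, where $T$ is finite étale over $S$ and maps into $U$.*

*Proof.* Assume first that $k$ is infinite. By Theorem D, every prime cycle has the form $[Y\to P]$ with $Y$ lci.

Apply Lemma 3.1 repeatedly. The dimension of the closed fiber drops until the residual scheme is empty (if $r<0$) or finite étale and mapping into $U$ (if $r=0$). So the cycle is an alternating sum of this last term and of cycles $[C\to P]$.

Each $C$ has class $c_1(\mathcal O(m))^c\cap[Q]$ in its ambient scheme $Q$. A general complete intersection of the same type has the same class. By Bertini's theorem it is empty if $r<0$. If $r=0$, it is finite étale and lies over $U$.

For finite $k$, apply this over $R(x)=R[x]_{\mathfrak mR[x]}$ to the pullback of a class $z$. The resulting relation spreads out over $R[x][1/g]$ for some $g$ with nonzero reduction $\bar g$. For every large $n$, choose a monic $f\in R[x]$ of degree $n$ whose reduction is separable and prime to $\bar g$. Then $R[x]/(f)$ is finite étale over $R$, and $g$ is invertible in it.

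Intersect the relation with the principal divisor $f=0$ and push forward to $P$. This proves the assertion for $nz$. Taking two consecutive values of $n$ proves it for $z$. ∎

**Corollary 3.3.** *Let $R$ be any regular local ring, and suppose that $P(K)\neq\varnothing$. Then $U$ has points in finitely many finite étale $R$-algebras whose degrees have greatest common divisor $1$.*

*Proof.* The point is defined over $R[1/g]$ for some $g\ne0$. By (E1), we can descend $P$, $U$, $g$ and the point. So we may assume that $R$ is essentially of finite type over $\mathbb Z$. Apply Theorem 3.2 to the closure of the point, and push forward to $\mathrm{CH}_0(S)=\mathbb Z$. ∎

**Proof of Theorem C.** The projective quadric is smooth over $R$. By Corollary 3.3 it has a point in a finite étale algebra of odd degree. Now apply (E6). ∎

## 4. Proof of Theorem B

For rings essentially of finite type over $\mathbb Z$, Theorem B is the case $P=S$ of Theorem 3.2. The general case needs an argument, because the maps in (E1) need not be flat.

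Let $\Phi$ be a perfect complex on a regular scheme, with support of codimension at least $h$. Put
$$z_h(\Phi)=\sum_{\operatorname{codim}x=h}\ \sum_i(-1)^i\operatorname{length}H^i(\Phi_x)\,[x].$$

Let $\mathfrak p\subset R$ be a prime of height $h>0$. By (E1), a finite free resolution of $R/\mathfrak p$ has the form $\Phi_0\otimes_AR$. Here $A\to R$ is local, $A$ is regular and essentially of finite type over $\mathbb Z$, and $\Phi_0$ is a finite free complex.

Replace $A\to R$ by $A(x)\to R(x)$, so that $A$ has infinite residue field. The specialization argument at the end of the proof of Theorem 3.2 works for any residue field, and it shows that this replacement is harmless.

**Step 1: supports.** For every proper ideal $I\subset A$ we have $\operatorname{ht}(IR)\le\operatorname{ht}I$. To see this, take a Cohen factorization $A\to A'\to\widehat R$. Here $A'$ is regular and flat over $A$, and $\widehat R$ is its quotient by $q$ regular parameters. Then
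$$\operatorname{ht}(I\widehat R)\le(\dim A'-q)-(\dim A'/IA'-q)=\operatorname{ht}I.$$

Call a closed subset of $\operatorname{Spec}A$ *small* if its preimage in $\operatorname{Spec}R$ has codimension at least $h$. By the inequality, a small set itself has codimension at least $h$. The support of $\Phi_0$ is small, since its preimage is $V(\mathfrak p)$.

**Step 2: reduction to complete intersections.** Apply Theorem D to the components of $z_h(\Phi_0)$. Then iterate Lemma 3.1 over $A$, with $P=\operatorname{Spec}A$, $r=-h$ and $S'=\operatorname{Spec}R$. We obtain an identity of cycles
$$z_h(\Phi_0)=\sum_i n_i[C_i\to\operatorname{Spec}A].$$
Each $C_i$ is cut out in some $\mathbb P^n_A$ by a tuple $s^{(i)}$ of $n+h$ forms of equal degree. Its image is small, by induction and the last assertion of Lemma 3.1.

For such a tuple $s$, put $\Phi(s)=R\Gamma(\mathbb P^n,\operatorname{Kos}(s))$, where $\operatorname{Kos}$ is the Koszul complex. This is a perfect complex, and its formation commutes with base change. Since $s^{(i)}$ is a regular sequence,
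$$z_h(\Phi(s^{(i)}))=[C_i\to\operatorname{Spec}A].$$

Let $W$ be the union of all the supports; it is small. The class $[\Phi_0]-\sum n_i[\Phi(s^{(i)})]$ in $K_0^W(\operatorname{Spec}A)$ comes from codimension $h+1$. By (E7), the same holds rationally for its pullback to $R$. The group of cycles is torsion-free, so
$$[V(\mathfrak p)]=\sum_i n_i\,z_h\big(\Phi(s^{(i)})\otimes^{\mathbf L}_A R\big).\tag{5}$$

**Step 3: each term of (5) is rationally trivial.** Fix one tuple $s=s^{(i)}$. Let $\mathbb A$ be the affine space over $R$ of all tuples of the same type. The universal zero scheme has codimension $n+h$ in $\mathbb P^n\times\mathbb A$. So the universal complex $\Phi_{\rm univ}$ has support of codimension at least $h$ in $\mathbb A$. Put $\zeta=z_h(\Phi_{\rm univ})$.

View $s$ as a section of $\mathbb A$. It meets the support of $\Phi_{\rm univ}$ in codimension at least $h$. The cycle $z_h(\mathbf Ls^*\Phi_{\rm univ})$ represents the Gysin pullback $s^!\zeta$. Indeed, the Euler characteristic of the Koszul complex of the section is additive, vanishes on modules of too small dimension, and equals the intersection multiplicity on the components of $\zeta$ [Fu, Example 7.1.2].

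The map $s^!$ is inverse to flat pullback, so it does not depend on the section $s$. Since $n+h\ge n+1$, some section consists of forms without a common zero. That section misses $\zeta$. Therefore $s^!\zeta=0$, and (5) proves Theorem B. ∎

## 5. Torsors

By (E2), we may assume from now on that $R$ has characteristic zero.

A generically trivial torsor under a reductive group over a regular local ring is trivial over every residue field. To see this, localize at the prime, cut successively by regular parameters, and apply the case of discrete valuation rings at each step. Hence its pullback to any domain is generically trivial. Conversely, a trivialization over $R[1/g]$ descends to some stage of (E1).

### Reduction to simply connected groups

**Proposition 5.1.** *Every generically trivial $G$-torsor $E$ over $R$ is induced by a generically trivial $G^{sc}$-torsor.*

*Proof.* By the remarks above, we may assume that $R$ is essentially of finite type over $\mathbb Z$. Reductive groups over $R$ are isotrivial, because $R$ is normal and local.

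Write $G=(G^{sc}\times\operatorname{rad}G)/Z$ with $Z$ finite central. Embed $Z$ in a quasi-trivial torus $Z'$, and put
$$G'=(G^{sc}\times\operatorname{rad}G\times Z')/Z.$$
This is a central extension of $G$ by $Z'$, with derived group $G^{sc}$. The Brauer group of a regular domain injects into that of its fraction field, so $E$ lifts to $G'$. The lift is generically trivial by Hilbert's Theorem 90. We may therefore assume that $G^{der}=G^{sc}$.

Let $\mu:G\to T=G/G^{der}$ be the quotient map. The $T$-torsor $E/G^{der}$ is trivial by (E2). This gives an equivariant map $\mu_E:E\to T$. Choose $\sigma\in E(K)$ and put $a=\mu_E(\sigma)$. It suffices to prove
$$a\in T(R)\,\mu(G(K)).\tag{6}$$
Indeed, if $a=u\,\mu(g)$ with $u\in T(R)$, then $\mu_E^{-1}(u)$ is a $G^{der}$-torsor inducing $E$. It has the $K$-point $\sigma g^{-1}$.

We have $T(R)=\bigcap_xT(R_x)$, where $x$ runs over the primes of height one, and $a\in T(R_x)$ for almost all $x$. So (6) follows from this claim.

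> For each $x$ there is $b\in\mu(G(K))$ such that $b\in a\,T(R_x)$, and $b\in T(R_y)$ for every other prime $y$ of height one.

The torsor $E$ is trivial over $R_x$. Hence $a\in\mu(g)\,T(R_x)$ for some $g\in G(K)$. Let $\mathcal O$ be the strict Henselization of $R_x$, and let $\varpi$ be a uniformizer. The Cartan decomposition gives
$$g=g_1\lambda(\varpi)g_2,\qquad g_1,g_2\in G(\mathcal O),$$
for a cocharacter $\lambda$ of $G_{\mathcal O}$.

The conjugacy class of $\lambda$ depends only on $g$. So does the parabolic subgroup $\bar g_1P(\lambda^{-1})\bar g_1^{-1}$ of the special fiber, because its points are the reductions of $G(\mathcal O)\cap gG(\mathcal O)g^{-1}$. Both are therefore Galois invariant, and hence defined over $k(x)$.

The class of $\lambda$ is thus a $k(x)$-point $c$ of the scheme of conjugacy classes of cocharacters of $G$. Let $C$ be the connected component containing $c$. It is finite étale over $S$. Composition with $\mu$ gives a cocharacter $\nu$ of $T_C$.

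Let $P\to C$ be the smooth projective scheme of parabolic subgroups of the type attached as above to the universal class. The point $c$ lifts to $P(k(x))$, and the closure of this lift has $\delta=-1$. By Theorem 3.2 this closure equals $\sum\operatorname{div}(f_i)$, where $f_i\in k(V_i)^\times$ and the $V_i\subset P$ are integral with $\delta(V_i)=0$.

Push this relation forward to $C$. The $V_i$ that do not dominate $C$ contribute zero, and we discard them. For the others, $L_i=k(V_i)$ is finite over the function field $k(C)$. We obtain
$$\overline{\{c\}}=\operatorname{div}(f),\qquad f=\prod_iN_{L_i/k(C)}(f_i).$$
Put
$$b=N_{k(C)/K}(\nu(f))=\prod_iN_{L_i/K}(\nu(f_i)).$$

For $y\ne x$, the function $f$ is a unit above $y$, so $b\in T(R_y)$. Over $\mathcal O$, the scheme $C$ splits into sections. On the unique section through $c$, the function $f$ is a uniformizer and $\nu=\mu\circ\lambda$. On all other sections $f$ is a unit. Hence $b/a\in T(\mathcal O)\cap T(K)=T(R_x)$.

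Finally, the generic point of $V_i$ gives a parabolic subgroup of $G_{L_i}$. Choose a Levi subgroup of it. The given conjugacy class contains a unique cocharacter $\lambda_i$ that is central in this Levi subgroup and for which $P(\lambda_i^{-1})$ is the given parabolic. By uniqueness, $\lambda_i$ is defined over $L_i$. Thus $\nu(f_i)=\mu(\lambda_i(f_i))$, and (E5) gives $b\in\mu(G(K))$. ∎

### Proof of Theorem A, parts 1 and 3

By (E1) and Proposition 5.1, we may assume that $R$ is essentially of finite type over $\mathbb Z$ and that $G$ is semisimple and simply connected. Condition $(*)$ is expressed by finitely presented data, so it can be retained in this reduction.

Both $G$ and $E$ are isotrivial [SGA3, XXIV, §4.1]. By (E3) and finite étale descent, $\overline E=E\times^G\overline G$ is a smooth projective $R$-scheme. It contains $E$ as a fiberwise dense open subscheme. Corollary 3.3, applied with $U=E$, gives finite étale $R$-algebras $R'_j$ that trivialize $E$ and whose degrees have greatest common divisor $1$. This proves part 3.

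Write $R=B_0/J$, where $B_0$ is a local ring of a polynomial ring over $\mathbb Z$. Let $B$ be the $J$-adic completion of $B_0$. It is an unramified regular local ring of characteristic zero. The pair $(B,JB)$ is Henselian, and $B/JB=R$.

By (E8), we can lift the following to $B$:

- the algebras $R_i$ and groups $G_i$ defining $G$, with Borel subgroups of the quasi-split $G_i$;
- the torsor $E$;
- the algebras $R'_j$, with the trivializations of $E$ over them.

Call the lifted group and torsor $\widetilde G$ and $\widetilde E$. Over $L=\operatorname{Frac}B$, the lifted trivializations give a zero-cycle of degree one on $\widetilde E_L$.

If $G$ satisfies $(*)$, so does $\widetilde G_L$, because the Dynkin schemes are finite étale and lift uniquely. Then $\widetilde E_L$ is trivial by (E4). By Liu's theorem, $\widetilde E$ is trivial over $B$. Hence $E$ is trivial. ∎

Condition $(*)$ was used only to apply (E4). This proves the reduction of the full conjecture to Serre's question stated in the introduction.

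## 6. All groups in dimension two

We prove Theorem A(2). As in [FP], we modify a torsor along a finite subscheme and use the rigidity of the trivial torsor.

By (E2) and Proposition 5.1, assume that $\dim R=2$ and that $G$ is semisimple and simply connected. Choose a surjection onto $R$ from a polynomial ring over $\mathbb Z$, possibly in infinitely many variables. Let $(B,J)$ be its Henselization along the kernel. Then $B$ is local, $B/J=R$, and $B$ is a filtered colimit of smooth $\mathbb Z$-algebras.

By (E8), the group $G$, the torsor $E$ and their finite étale splittings lift to $B$. This gives a torsor $\widetilde E$, and by (E3) a smooth projective compactification $\widetilde P$ of it. All these objects descend to a smooth $\mathbb Z$-algebra.

We use the following consequence of Zariski's main theorem for Henselian pairs.

> (†) A separated $B$-scheme of finite type whose reduction modulo $J$ is finite over $R$ is the disjoint union of a finite $B$-scheme and a scheme with empty reduction.

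**Step 1: lifting a resolution.** After finitely many blow-ups of closed points, $Y\to\operatorname{Spec}R$, the generic section of $E$ extends to a morphism $\phi:Y\to\widetilde P$. The closed fiber of $Y$ has dimension at most one, and $H^1(Y,\mathcal O_Y)=0$.

We lift these blow-ups one at a time. Suppose a stage has been lifted. On an affine neighborhood of the next center, lift its two equations to functions $a,b$. By (†), after shrinking the neighborhood, $V(a,b)$ is finite over $B$. It is therefore closed in the whole lifted stage. Glue the hypersurface $av=bu$, in $\mathbb P^1$ over this neighborhood, to the complement of $V(a,b)$.

We obtain a finitely presented projective $B$-scheme $\widetilde Y$ with $\widetilde Y\otimes_BR=Y$. The map $\widetilde Y\to\operatorname{Spec}B$ is an isomorphism over a neighborhood of the generic point of $\operatorname{Spec}R$.

**Step 2: modifying the torsor.** The pullback of $\widetilde E$ to $\widetilde P$ is trivial over the dense open $\widetilde E$. Apply Liu's semilocal theorem on a model of $\widetilde P$ that is smooth over $\mathbb Z$. It gives a trivialization $\tau$ on a quasi-compact open $\Omega\subset\widetilde P$ containing the images of all generic points of the closed fiber of $Y$.

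Give $\widetilde P\setminus\Omega$ a finitely presented scheme structure, and put $Z=\phi^{-1}(\widetilde P\setminus\Omega)$. This scheme is proper with finite closed fiber, so it is finite over $R$. It misses the generic point of $Y$.

Choose an affine open of $\widetilde Y$ containing $Z$. Since $\widetilde P$ is smooth, (E8) gives a separated étale scheme $V$ over this open, with the same reduction modulo $J$, on which $\phi$ extends to $\widetilde\phi:V\to\widetilde P$. Put $\widetilde Z=\widetilde\phi^{-1}(\widetilde P\setminus\Omega)$. By (†), we may shrink $V$, without changing its reduction, so that $\widetilde Z$ is finite over $B$.

The finite map $\widetilde Z\to\widetilde Y$ is a closed immersion modulo $J$. By Nakayama's lemma it is a closed immersion. The preimage of its image in $V$ is the disjoint union of $\widetilde Z$ and a closed subscheme with empty reduction. Remove the latter. Now $V$ and $\widetilde Y\setminus\widetilde Z$ form an elementary Nisnevich cover of $\widetilde Y$.

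Use $\widetilde\phi^*\tau$ to glue the trivial torsor on $V$ to the pullback of $\widetilde E$ on $\widetilde Y\setminus\widetilde Z$. The resulting torsor $E'$ on $\widetilde Y$ has two properties:

- $E'|_Y$ is trivial, because the unit section and $\phi^*\tau$ glue;
- for some $g\in B\setminus J$, the pair $(\widetilde Y,E')$ is isomorphic over $B[1/g]$ to $(\operatorname{Spec}B[1/g],\widetilde E)$.

**Step 3: rigidity.** Write $B$ as a filtered colimit, along local maps, of local rings $B_\alpha$ essentially smooth over $\mathbb Z$. Put $J_\alpha=\ker(B_\alpha\to R)$, so that $R=\varinjlim B_\alpha/J_\alpha$.

For large $\alpha$, all the data above descend to $B_\alpha$. In particular, the trivialization of $E'|_Y$ descends to $Y_\alpha=\widetilde Y_\alpha\otimes B_\alpha/J_\alpha$.

The closed fiber of $Y_\alpha$ becomes that of $Y$ after a field extension. So it has dimension at most one, and $H^1$ is right exact on coherent sheaves on $Y$ and on $Y_\alpha$. It follows that $H^1(\mathcal O)$ vanishes on both closed fibers. By Nakayama's lemma it vanishes on $Y_\alpha$. Therefore $H^1$ vanishes for every globally generated coherent sheaf on $Y_\alpha$.

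The obstructions to extending the trivialization of $E'$ to the successive thickenings of $Y_\alpha$ lie in the groups
$$H^1\big(Y_\alpha,\ \operatorname{Lie}(G_\alpha)\otimes J_\alpha^n\mathcal O/J_\alpha^{n+1}\mathcal O\big)=0 .$$
Let $\widehat B$ be the $J_\alpha$-adic completion of $B_\alpha$. By Grothendieck's existence theorem, $E'$ is trivial on $\widetilde Y_\alpha\otimes\widehat B$. Hence $\widetilde E$ is trivial over $\widehat B[1/g]$, and $g\neq0$ in $\widehat B$.

The ring $\widehat B$ is an unramified regular local ring, so Liu's theorem makes $\widetilde E$ trivial over $\widehat B$. Pulling back along $\widehat B\to B_\alpha/J_\alpha\to R$ shows that $E$ is trivial. ∎
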